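\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\dv}{div}
\newenvironment{pf}{\par\smallskip\noindent\textit{Proof:} }{\hfill$\square$\par\medskip}

\begin{document}

\title[infinitely many self shrinking donuts]{Infinitely many embedded self shrinking donuts in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
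In this note we construct infinitely many noncongruent embedded self shrinkers in $\R^4$ diffeomorphic to $S^1\times S^2$. Each consists of two copies of the round shrinking sphere joined by one catenoidal neck, which runs along a long unknotted curve. It follows that the compactness and finiteness theorems for rotationally symmetric donuts fail without the symmetry, even under entropy and diameter bounds, and that diffeomorphic closed self shrinkers in $\R^4$ need not be isotopic. The same construction realizes the double of the exterior of all but finitely many torus knots as an embedded self shrinker.
\end{abstract}
\maketitle

\section{Introduction}

A hypersurface $M^n\subset\R^{n+1}$ is a self shrinker if
\begin{equation}\label{se}
H=\frac{\langle \mathbf x,\nu\rangle}{2},
\end{equation}
so that $\sqrt{-t}\,M$ is a mean curvature flow. Since these flows model singularities, one would like to know how many self shrinkers there are of a given topological type. In $\R^3$, Brendle \cite{Bren} proved that the only embedded one diffeomorphic to $S^2$ is round. The next type to consider is that of the ``donuts'' $S^1\times S^{n-1}$, of which Angenent \cite{Ang} found a rotationally symmetric example in every dimension. Mramor \cite{Mra} asked whether this example is the only embedded self shrinking donut, and as evidence he proved compactness and finiteness theorems in the rotationally symmetric class.
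\medskip

That class is now understood. Ma, Muhammad and M{\o}ller \cite{MMM} extended Mramor's theorems. Very recently Perdomo and Wei \cite{PW} proved that Angenent's donut is the only rotationally symmetric one, a question going back to Kleene and M{\o}ller \cite{KM}; see also Duan \cite{Duan} for $n=2$ and Peng \cite{Peng} for the reflection symmetric case. On the other hand, Palasek \cite{Pal} has found an embedded shrinking torus in $\R^3$ without rotational symmetry. This leaves the question of whether embedded donuts are at least finite in number, or form a compact family. In $\R^3$, embedded self shrinkers of bounded genus and entropy are compact by Colding and Minicozzi \cite{CM1}. In higher dimensions, Barbosa, Sharp and Wei \cite{BSW} obtain compactness when the index is also bounded.
\medskip

We show that in $\R^4$ both finiteness and compactness fail. For coprime integers $1\le p\le q$, let $X_{p,q}$ be the exterior of the $(p,q)$ torus knot in $S^3$, that is, the complement of an open tubular neighborhood of the knot. When $p=1$ the knot is trivial and $X_{1,q}$ is a solid torus.

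\begin{thm}\label{thm1}
There is $q_0$ such that for all coprime $1\le p\le q$ with $q\ge q_0$ there is a closed embedded self shrinker $\Sigma_{p,q}\subset\R^4=\C^2$ with the following properties.
\begin{enumerate}
\item It is invariant under $(z_1,z_2)\mapsto(e^{ipt}z_1,e^{iqt}z_2)$, $t\in\R$.
\item It bounds a region diffeomorphic to $X_{p,q}\times[0,1]$ with corners rounded, so it is diffeomorphic to the double of $X_{p,q}$.
\item As $q\to\infty$, it converges to the round sphere of radius $\sqrt6$ in Hausdorff distance, and with multiplicity two as a varifold.
\end{enumerate}
In particular, $\R^4$ contains infinitely many pairwise noncongruent embedded self shrinkers diffeomorphic to $S^1\times S^2$.
\end{thm}

We know of no earlier infinite family of closed embedded self shrinkers with fixed dimension and diffeomorphism type. For instance, the cohomogeneity one constructions of McGrath \cite{McG} and Riedler \cite{Rie} give one example for each symmetry type. Our second result locates the entropy $\lambda$ of the new examples. Below, $\lambda(S^3)\approx1.453$ is the entropy of the round sphere.

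\begin{thm}\label{thm2}
There are constants $0<c<C$ such that, for $q\ge q_0$,
\[
e^{-Cq}\le 2\lambda(S^3)-\lambda(\Sigma_{p,q})\le e^{-cq}.
\]
\end{thm}

Lastly we record what this means for the space of donuts. Items (1) and (2) below should be compared with Theorems 1.1 and 1.3 of \cite{Mra}. Item (3) should be compared with the theorem of Mramor and Wang \cite{MW} that closed embedded self shrinkers in $\R^3$ are unknotted, so that their genus determines their isotopy class.

\begin{thm}\label{thm3}
Let $\mathcal D$ be the set of embedded self shrinkers in $\R^4$ which are diffeomorphic to $S^1\times S^2$, have entropy less than $3$ and lie in the ball $B(0,3)$.
\begin{enumerate}
\item $\mathcal D$ contains a sequence with no smoothly convergent subsequence, even if multiplicity is allowed.
\item The entropy takes infinitely many values on $\mathcal D$.
\item $\mathcal D$ contains self shrinkers which are not isotopic in $\R^4$ to Angenent's donut.
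\end{enumerate}
\end{thm}

The examples are doublings. The general scheme, in which Green's functions of the Jacobi operator are matched to small catenoids, is due to Kapouleas and Yang \cite{KY} and Kapouleas \cite{Kap}. Kapouleas and McGrath \cite{KMc} used it to double the shrinking sphere in $\R^3$, and Kapouleas and Zou \cite{KZ} doubled the equator of $S^4$ using necks at points. Chu and Stern \cite{CS} interpret the balancing condition through an electrostatic energy, as we also do. In these works the necks become small because there are many of them, so the topology grows without bound.
\medskip

What is new here is that a single neck suffices if it is long. We take the neck to be a catenoid times the $(1,q)$ torus knot. As $q$ grows this curve fills out a torus, and it acts on the two sheets like $q$ parallel necks, but it remains an unknot. It is also an orbit of a circle action, so the problem reduces to one for surfaces as in Hsiang and Lawson \cite{HL}. The quotient collapses as $q\to\infty$, so we give the gluing argument in full. It is fairly short, because the neck is exponentially small in $q$ and every estimate may therefore lose a power of $q$. The use of torus knots is special to $\R^4$, and we do not obtain closed examples in higher dimensions.

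\section{Background on the Gaussian area and reduction by symmetry}

Self shrinkers in $\R^4$ are the critical points of the Gaussian area
\[
F(M)=(4\pi)^{-3/2}\int_M e^{-|\mathbf x|^2/4}.
\]
The entropy $\lambda(M)$ is the supremum of $F$ over all translates and dilates of $M$. For a closed self shrinker, $\lambda(M)=F(M)$ \cite[Lemma 7.10]{CM2}.
\medskip

We identify $\R^4\setminus\{0\}$ with $S^3\times\R$ by $\mathbf x=\sqrt6\,e^hz$, where $z\in S^3$ and $h\in\R$. The Euclidean metric is $6e^{2h}$ times the product metric, and from now on all geometric quantities refer to the product metric. We then have
\begin{equation}\label{area}
F(M)=\frac{\lambda(S^3)}{2\pi^2}\,\cA(M),\qquad \cA(M)=\int_M e^{-f},
\end{equation}
where $f(h)=\frac32(e^{2h}-1)-3h=3h^2+O(h^3)$. So a hypersurface with unit normal $\nu$ is a self shrinker exactly when
\[
\cH:=-\dv\nu+f'(h)\langle\nu,\partial_h\rangle
\]
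vanishes. The linearization of $\cH$ on normal graphs is the Jacobi operator
\[
\cJ=\Delta-\nabla f\cdot\nabla+|A|^2+(\operatorname{Ric}+\nabla^2f)(\nu,\nu),
\]
which is symmetric with respect to the weight $e^{-f}$. The round shrinking sphere is $\{h=0\}$, and its Jacobi operator is
\[
L=\Delta_{S^3}+6.
\]
For the graph of a small function $h$ on $S^3$, with the upward normal,
\begin{equation}\label{graph}
\cH=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}+\frac{f'(h)}{\sqrt{1+|\nabla h|^2}}
=Lh+O\big(h^2+|\nabla h|^2(|h|+|\nabla^2h|)\big).
\end{equation}
The eigenvalues of $-\Delta_{S^3}$ are $k(k+2)$, so $L$ is invertible. In terms of the distance $d$ between its two arguments, the kernel of $L^{-1}$ is
\begin{equation}\label{kernel}
\Gamma=-\frac{\sin(\sqrt7(\pi-d))}{4\pi\sin(\sqrt7\pi)\sin d}=-\frac1{4\pi d}+O(1),\qquad|\nabla\Gamma|\le Cd^{-2}.
\end{equation}

Next we impose the symmetry. All functions and hypersurfaces below are invariant under the circle action of theorem \ref{thm1} and under complex conjugation. Write $z=(\cos\eta\,e^{i\alpha_1},\sin\eta\,e^{i\alpha_2})$. The orbits with $0<\eta<\pi/2$ are $(p,q)$ torus knots of length $2\pi q\,m(\eta)$, where
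\[
m(\eta)=\big(\sin^2\eta+(p/q)^2\cos^2\eta\big)^{1/2}.
\]
They form a surface $Q$ with coordinates $\eta$ and $y=\alpha_1-\frac pq\alpha_2\in\R/\frac{2\pi}q\mathbb Z$, and with quotient metric
\[
d\eta^2+m(\eta)^{-2}\sin^2\eta\cos^2\eta\;dy^2 .
\]
Conjugation acts by $y\mapsto-y$. Put $\beta=\log m$. On invariant functions $\Delta_{S^3}=\Delta_Q+\nabla\beta\cdot\nabla$. Likewise, an invariant hypersurface corresponds to a surface in $Q\times\R$, on which $\cH$ and $\cJ$ are computed with the weight $e^{\beta-f}$. For $\eta$ in a compact subinterval of $(0,\pi/2)$, the metric coefficients and $\beta$ are bounded with all their derivatives, uniformly in $p$ and $q$.
\medskip

The neck will follow the orbit $\gamma=\gamma_a$ given by $(\eta,y)=(a,0)$. The parameter $a$ ranges over a compact interval $I\subset(0,\pi/2)$, fixed in section \ref{sec3}. Let $r$ be the distance to $\gamma$. There is a constant $c_0>0$ such that, with $\delta=c_0/q$, the set $\{r<4\delta\}$ is a tubular neighborhood of $\gamma$. On its quotient we use geodesic normal coordinates $x=(x_1,x_2)=r(\cos\theta,\sin\theta)$, with the $x_1$ axis in the direction of $\partial_\eta$. Conjugation is then $\theta\mapsto-\theta$, and
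\begin{equation}\label{normal}
g_{ij}=\delta_{ij}+O(r^2),\qquad\beta=\beta(a)+\beta_1x_1+O(r^2),\qquad\beta_1=\beta'(a).
\end{equation}
The natural local length scale is $\rho=\min\{r,\delta\}$.
\medskip

Throughout, $q$ is large and the constants $c,C>0$ are independent of $p,q,a$. We write $A\lesssim B$ if $|A|\le q^CB$. For a function $v$, we write $v=O_*(B)$ if $\rho^k|\nabla^kv|\lesssim B$ for each $k\ge0$; only finitely many $k$ will be used. For second order operators, $\cJ=\cJ'+O_*(B)$ means that the coefficients of $\rho^2(\cJ-\cJ')$ with respect to $1$, $\rho\nabla$ and $\rho^2\nabla^2$ are $O_*(B)$.

\section{Proof of theorem \ref{thm1}}\label{sec3}

Away from the neck, the two sheets will be close to the graphs of $\pm\tau G$, where $\tau$ is the size of the neck and
\[
G=G_a=2\pi\int_{\gamma}\Gamma(\cdot,z)\,ds(z),\qquad\text{so that}\quad LG=2\pi\delta_\gamma .
\]
We first compute the average $\bar G(\eta)$ of $G$ over the tori $\{\eta=\text{const}\}$. With $\sigma=\sin\eta\cos\eta$, the equation $Lv=0$ for a function of $\eta$ reads $(\sigma v')'+6\sigma v=0$. Let $P$ be the solution which is regular at $\eta=0$, with $P(0)=1$, and let $\widetilde P(\eta)=P(\pi/2-\eta)$.

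\begin{lem}\label{ode}
The function $P$ has a first zero $\eta_*$, which lies in $(\pi/4,\pi/2)$. Moreover there is a constant $\omega>0$ such that
\begin{equation}\label{gbar}
\bar G(\eta)=\frac{q\,m(a)}{\omega}\,P(\min\{\eta,a\})\,\widetilde P(\max\{\eta,a\}).
\end{equation}
\end{lem}
\begin{pf}
The function $v=\cos2\eta$ satisfies $(\sigma v')'+8\sigma v=0$, so $(\sigma(P'v-Pv'))'=2\sigma Pv$. If $P$ had a first zero in $(0,\pi/4]$, then integrating up to that zero would give a nonpositive left side and a positive right side. Hence $P>0$ on $[0,\pi/4]$. As long as $P$ is positive, $\sigma P'$ is negative and decreasing. Since $1/\sigma$ is not integrable at $\pi/2$, it follows that $P$ vanishes somewhere in $(\pi/4,\pi/2)$.

The Wronskian $\omega=\sigma(P\widetilde P'-P'\widetilde P)$ is constant, and equals $-P(\pi/4)P'(\pi/4)>0$. The function $\bar G$ is continuous, is regular at $0$ and $\pi/2$, and solves the equation for $\eta\ne a$. The volume element of $S^3$ is $4\pi^2\sigma\,d\eta$, and $2\pi\delta_\gamma$ has mass $4\pi^2qm(a)$. So $\sigma\bar G'$ jumps by $qm(a)$ at $a$, which gives \eqref{gbar}.
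\end{pf}

The product $P\widetilde P$ is positive on $(\pi/2-\eta_*,\eta_*)$ and vanishes at the endpoints. We fix an interval $I=[a_-,a_+]$ inside this one, with $a_-<\pi/4<a_+$, such that $P\widetilde P(a_\pm)\le\frac14P\widetilde P(\pi/4)$. Note that $m\le1$ and $m(\pi/4)\ge1/\sqrt2$. So \eqref{gbar} gives, for $a\in I$,
\begin{equation}\label{pos}
cq\le\bar G_a\le Cq,\qquad|\bar G_a'|\le Cq,\qquad\bar G_{\pi/4}(\pi/4)-\bar G_{a_\pm}(a_\pm)\ge cq .
\end{equation}

Now we describe $G$ itself.

\begin{lem}\label{green}
Let $a\in I$.
\begin{enumerate}
\item On $S^3\setminus\gamma$ we have $G=\bar G+\log\rho+O(\log q)$.
\item There are numbers $R=\bar G(a)+O(\log q)$ and $b\lesssim1$ such that, for $r\le2\delta$,
\[
G=\log r+R+x_1\Big(b-\frac{\beta_1}2\log r\Big)+O_*(r^{3/2}).
\]
\item $R$ is a $C^1$ function of $a$, and $R'=2b+\beta_1R$.
\end{enumerate}
\end{lem}
\begin{pf}
(1) Let $z_t$ be obtained from $z$ by increasing $\alpha_1$ by $t$. Then $\bar G(z)$ is the average of $G(z_t)$ over $0\le t\le2\pi/q$, and $d(z,z_t)\le2\pi/q$ for such $t$. The curve $\gamma$ is a closed geodesic of the flat torus $\{\eta=a\}$, with adjacent strands at distance comparable to $1/q$. So its length in any ball of radius $d$ is at most $C(d+qd^2)$.

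We split $\gamma$ into the part within distance $20/q$ of $z$ and the rest. On the second part, \eqref{kernel} gives $|\Gamma(z,\cdot)-\Gamma(z_t,\cdot)|\le C/(qd^2)$, and this integrates to $O(\log q)$. The first part is a bounded number of nearly straight arcs of length $O(1/q)$. By \eqref{kernel} it contributes $\log(q\rho(z))+O(1)$ to $G(z)$, and at most $C+C|\log(q\rho(z_t))|$ in absolute value to $G(z_t)$. The last expression has bounded average in $t$, which proves (1).

(2) By \eqref{normal}, on the disk $\{r<4\delta\}$ in $Q$ we have
\begin{equation}\label{Llog}
L(\log r)=2\pi\delta_0+\frac{\beta_1x_1}{r^2}+O_*(|\log r|),\qquad L(x_1\log r)=\frac{2x_1}{r^2}+O_*(|\log r|).
\end{equation}
So $G_1=G-\log r+\frac{\beta_1}2x_1\log r$ satisfies $LG_1=O_*(|\log r|)$ across the origin, and $G_1\lesssim1$ by (1). Interior $W^{2,4}$ estimates give $\|G_1\|_{C^{1,1/2}(\{r<3\delta\})}\lesssim1$. Since $G_1$ is even in $x_2$, it follows that $G_1-R-bx_1\lesssim r^{3/2}$, where $R=G_1(0)$ and $b=\partial_1G_1(0)$. Schauder estimates on dyadic annuli give the corresponding bounds for derivatives. The estimate for $R$ follows from (1) by letting $r\to0$.

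(3) For fixed $p$ and $q$, the estimates just used show that $R$ and $b$ are continuous in $a$. The symmetry of $\Gamma$ gives $\int_{\gamma_{a'}}G_a=\int_{\gamma_a}G_{a'}$, that is,
\[
m(a')\,G_a(a',0)=m(a)\,G_{a'}(a,0).
\]
Put $e=a'-a$, so that $m(a')/m(a)=1+\beta_1e+O(e^2)$. Inserting (2) on both sides, we get
\[
\log|e|+R(a)+e(b+\beta_1R)+\frac{\beta_1}2e\log|e|=\log|e|+R(a')-eb+\frac{\beta_1}2e\log|e|+o(e).
\]
This is the claim.
\end{pf}

The upper half of a catenoid of waist $\tau$ is the graph of $\tau\arccosh(r/\tau)$, and
\[
\arccosh(r/\tau)=\log(2r/\tau)+O_*(\tau^2/r^2)\qquad\text{for }r\ge2\tau .
\]
To match this graph with $\tau G$, we set
\begin{equation}\label{tau}
\tau=\tau(a)=2e^{-R(a)},\qquad\text{so that}\quad e^{-Cq}\le\tau\le e^{-cq}
\end{equation}
by \eqref{pos}. In particular $\log\tau\lesssim1$, and any positive power of $\tau$ absorbs the factors $q^C$ hidden in our notation. By lemma \ref{green} and interior estimates, $G=O_*(1)$ on $\{r\ge\tau\}$.
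\medskip

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $r_0=\tau^{3/5}$, and on $\{r\ge\tau\}\subset S^3$ define
\[
h_a=\chi(r/r_0)\,\tau G+\big(1-\chi(r/r_0)\big)\,\tau\arccosh(r/\tau).
\]
By lemma \ref{green} and \eqref{pos}, we have $G\ge\log(2r/\tau)-C\log q\ge1$ when $r_0\le r\le\delta$, and $G\ge cq$ when $r\ge\delta$. Hence $h_a>0$ for $r>\tau$, and $h_a\ge\tau$ for $r\ge2\tau$. The graphs of $\pm h_a$ therefore fit together to form a smooth closed embedded hypersurface $M_a$. It bounds the region
\begin{equation}\label{region}
\{r\ge\tau,\ |h|\le h_a\},
\end{equation}
which is $X_{p,q}\times[0,1]$ with corners rounded.

We orient $M_a$ by the normal pointing out of this region, and put $E=\cH(M_a)$. On the part of $M_a$ with $r\le2\delta$ we use coordinates $(s,\theta)$, where $r=\tau\cosh s$ and $s$ has the sign of $h$. In these coordinates the Jacobi operator of the Euclidean catenoid is
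\[
\cJ_0=r^{-2}\big(\partial_s^2+\partial_\theta^2+2\sech^2s\big).
\]
It annihilates $\tanh s$, $1-s\tanh s$ and $\sech s\cos\theta$. The last of these corresponds to moving the neck in the $\eta$ direction, and we cut it off by setting
\[
\xi=\big(1-\chi(r/\tau^{1/2})\big)\sech s\cos\theta .
\]
Let $d\mu$ be the measure $e^{-f}dA$ on $M_a$ divided by the length $|\gamma|$. For $r\le2\delta$ it induces the measure $(1+O_*(r))\,r^2ds\,d\theta$ on the quotient, and $\int_{M_a}\rho^{-2}d\mu\lesssim1$.

Finally, let $[v]_k$ denote, at each point, the $C^{k,1/2}$ norm of $v$ on the ball of radius $\rho/10$, after rescaling the metric by $\rho^{-2}$. We use the norms
\[
\|u\|_2=\sup\,[u]_2,\qquad\|\psi\|_0=\sup\rho^2[\psi]_0 .
\]

\begin{lem}\label{error}
On $M_a$ we have
\begin{equation}\label{compare}
\cJ=\cJ_0+O_*(r)\quad\text{for }r\le2\delta,\qquad\cJ=L+O_*(\tau+\tau^2/\rho^2)\quad\text{for }r\ge2\tau,
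\end{equation}
where in the second formula each sheet is identified with a domain in $S^3$. Moreover $\|E\|_0\lesssim\tau^{8/5}$, and
\begin{equation}\label{force}
\int_{M_a}E\,\xi\,d\mu-2\pi\tau^2\Big(R'-\frac{\beta_1}2\Big)\lesssim\tau^{11/5}.
\end{equation}
\end{lem}
\begin{pf}
For $r_0\le r\le2\delta$, lemma \ref{green} gives
\begin{equation}\label{expand}
h_a=\tau\log\frac{2r}\tau+w+O_*\Big(\frac{\tau^3}{r^2}+\tau r^{3/2}\Big),\qquad w=\chi(r/r_0)\,\tau x_1\Big(b-\frac{\beta_1}2\log r\Big).
\end{equation}
In particular $h_a-\tau\arccosh(r/\tau)=O_*(\tau r)$ there. So at any point with $r\le2\delta$, after rescaling by $1/r$, the surface differs from the catenoid by $O_*(\tau)$. By \eqref{normal}, the rescaled metric differs from the Euclidean one by $O_*(r^2)$, and the weight contributes terms of size $O_*(r)$. This gives the first part of \eqref{compare}. The second part follows from the formula for $\cJ$, since $h_a=O_*(\tau)$ and $f''(h)=6+O(h)$.

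We compute $E$ in three regions. For $r\le r_0$ the surface is the Euclidean catenoid, whose normal is $(-\sech s\,e^{i\theta},\tanh s)$. Its second fundamental form has size $\tau/r^2$, and the horizontal part of its normal has size $\tau/r$. The metric differs from the Euclidean one by a horizontal tensor of size $O(r^2)$ which is independent of $h$. So the mean curvature is $O_*(\tau)$. The term $f'(h)\langle\nu,\partial_h\rangle$ is also $O_*(\tau)$, and only $-\langle\nabla\beta,\nu\rangle$ remains:
\[
E=\frac{\beta_1\tau x_1}{r^2}+O_*(\tau)\qquad(r\le r_0).
\]
For $r\ge r_0$, \eqref{graph} gives $E=Lh_a+O_*(\tau^3/\rho^4+\tau^2)$ on both sheets. Let $\Delta_0$ be the Euclidean Laplacian in $x$. Using \eqref{Llog}, \eqref{expand} and $LG=0$, we find
\begin{align*}
E&=\frac{\beta_1\tau x_1}{r^2}+\Delta_0w+O_*\Big(\frac{\tau^3}{r^4}+\frac{\tau}{r^{1/2}}\Big)&&(r_0\le r\le2r_0),\\
E&=O_*\Big(\frac{\tau^3}{\rho^4}+\tau^2\Big)&&(r\ge2r_0).
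\end{align*}
In all three regions $\rho^2E=O_*(\tau r_0)=O_*(\tau^{8/5})$.

For \eqref{force}, put $r_1=2r_0$ and note that $\xi=\tau x_1/r^2$ for $r\le r_1$. The $O_*$ terms in $E$, and the $O_*(r)$ term in $d\mu$, contribute at most
\[
q^C\big(\tau^2r_0+\tau^4r_0^{-3}+\tau^2r_0^{1/2}\big)\lesssim\tau^{11/5}.
\]
Up to errors of this size, the term $\beta_1\tau x_1/r^2$ contributes on each sheet
\[
\int_0^{\arccosh(r_1/\tau)}\!\!\int_0^{2\pi}\beta_1\tau^2\cos^2\theta\,d\theta\,ds\approx\pi\beta_1\tau^2\log\frac{2r_1}\tau .
\]
For the term $\Delta_0w$, write $w=W(r)\cos\theta$. The function $x_1/r^2$ is harmonic and $w$ vanishes for $r\le r_0$, so Green's formula gives
\[
\int_{r_0<r<r_1}\frac{\tau x_1}{r^2}\,\Delta_0w\,dx=\pi\tau\Big(W'(r_1)+\frac{W(r_1)}{r_1}\Big)=\pi\tau^2\Big(2b-\beta_1\log r_1-\frac{\beta_1}2\Big).
\]
Since $\log(2/\tau)=R$, the two contributions add up to $\pi\tau^2(2b+\beta_1R-\beta_1/2)$ on each sheet. Now apply lemma \ref{green}(3).
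\end{pf}

Next we invert $\cJ$, up to the obstruction coming from $\xi$. Fix a nonzero smooth function $\zeta\ge0$ supported in $[-1,1]$, and put $Z=r^{-2}\zeta(s)\cos\theta$. Then $\int Z\xi\,d\mu$ lies between two positive constants.

\begin{lem}\label{linear}
There is a linear map $\psi\mapsto(\cR\psi,\kappa(\psi))$, where $\cR\psi$ is a function on $M_a$ and $\kappa(\psi)\in\R$, such that
\[
\cJ\cR\psi=\psi+\kappa(\psi)Z,\qquad\|\cR\psi\|_2+|\kappa(\psi)|\lesssim\|\psi\|_0 .
\]
\end{lem}
\begin{pf}
Suppose $\|\psi\|_0\le1$. It is enough to find $u$ and $\kappa$, linear in $\psi$, with
\begin{equation}\label{param}
\|u\|_2+|\kappa|\lesssim1,\qquad\|\cJ u-\psi-\kappa Z\|_0\lesssim\tau^{1/8},
\end{equation}
since a Neumann series then removes the error. Put $\psi_{out}=\chi(r/\tau^{1/2})\psi$ and $\psi_{in}=\psi-\psi_{out}$. We solve for these two parts separately and then match the solutions.
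\medskip

\emph{The sheets.} Let $\psi_{out}^\pm$ be the restrictions of $\psi_{out}$ to the upper and lower sheets, viewed as functions on $S^3$, and let $v^\pm=L^{-1}\psi_{out}^\pm$. As in the proof of lemma \ref{green}(1), the integral of $|\Gamma(z,\cdot)|$ over an orbit in $\{r\le\delta\}$ is $\lesssim1+|\log d|$, where $d$ is the distance from $z$ to that orbit. Also $|\psi^\pm_{out}|\le C\rho^{-2}$, and $\psi^\pm_{out}=0$ for $r\le\tau^{1/2}$. Integrating over the orbits gives $v^\pm\lesssim1+|\log\tau|^2\lesssim1$, and then $[v^\pm]_2\lesssim1$ by Schauder estimates. Since $Lv^\pm=0$ for $r<\tau^{1/2}$ and $v^\pm$ is constant on $\gamma$, interior estimates give
\begin{equation}\label{vnear}
[v^\pm-v^\pm(\gamma)]_2\lesssim r/\tau^{1/2}\qquad(r\le\tau^{1/2}/2).
\end{equation}

\emph{The neck.} Regard $\psi_{in}$ as a function on the whole cylinder $\R\times S^1$. It is even in $\theta$ and supported in $|s|\le S$, where $\tau\cosh S=2\tau^{1/2}$; note that $S\lesssim1$. We solve
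\[
\cJ_0U=\psi_{in}+\kappa Z
\]
by writing $U=U_0+U_1$, where $U_0$ is independent of $\theta$ and $U_1$ has mean zero in $\theta$.

The operator $-\partial_s^2-2\sech^2s$ on $L^2(\R)$ has spectrum $\{-1\}\cup[0,\infty)$, with ground state $\sech s$. So on functions which are even and have mean zero in $\theta$, the operator $-r^2\cJ_0$ has kernel spanned by $\sech s\cos\theta$, and the rest of its spectrum lies in $[1,\infty)$. Choose $\kappa$ so that $r^2(\psi_{in}+\kappa Z)$ is orthogonal to this kernel in $L^2(ds\,d\theta)$; then $|\kappa|\le C$. Let $U_1$ be the solution in $L^2$ which is orthogonal to the kernel. Its $L^2$ norm is at most $C\sqrt S$, so $[U_1]_2\lesssim1$. For $|s|\ge S$, the function $N(s)=\|U_1(s,\cdot)\|_{L^2(S^1)}$ satisfies $N''\ge N/4$. It therefore decays at least as fast as $e^{-(|s|-S)/2}$, and by interior estimates so does $[U_1]_2$.

The function $U_0$ solves an ordinary differential equation with homogeneous solutions $\tanh s$ and $1-s\tanh s$. Take first the solution with zero initial data at $s=0$. By variation of parameters it is bounded by a power of $S$ for $|s|\le S$. For $\pm s\ge S$ it equals $A^\pm|s|+B^\pm+O_*(\tau^2/r^2)$, with $A^\pm,B^\pm\lesssim1$. Adding $k_1\tanh s+k_2(1-s\tanh s)$ changes $B^\pm$ by $\pm k_1+k_2$. So there is a unique choice of $k_1,k_2\lesssim1$ after which
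\[
B^\pm=v^\pm(\gamma).
\]
We make this choice and put $\ell^\pm=A^\pm|s|+B^\pm$. Then $[U]_2\lesssim1$ for $r\le\delta$, and
\begin{equation}\label{Ufar}
[U-\ell^\pm]_2\lesssim(\tau^{1/2}/r)^{1/2}\qquad(4\tau^{1/2}\le r\le\delta).
\end{equation}

\emph{Matching.} Put $V^\pm=v^\pm+A^\pm G$, so that $LV^\pm=\psi_{out}^\pm$ away from $\gamma$. By the choice \eqref{tau} of $\tau$, we have $G=|s|+O_*(r+\tau^2/r^2)$ for $2\tau\le r\le\delta$. With \eqref{vnear} this gives
\begin{equation}\label{Vnear}
[V^\pm-\ell^\pm]_2\lesssim r/\tau^{1/2}\qquad(\tau^{3/4}\le r\le\tau^{1/2}/2).
\end{equation}
Define $u=U$ for $r\le\tau^{3/4}$ and $u=V^\pm$ for $r\ge2\tau^{1/4}$. In between, define
\[
u=\ell^\pm+\big(1-\chi(r/\tau^{1/4})\big)(U-\ell^\pm)+\chi(r/\tau^{3/4})(V^\pm-\ell^\pm).
\]
Clearly $\|u\|_2\lesssim1$. In the first two regions, \eqref{compare} gives the error bound in \eqref{param}. In the intermediate region, \eqref{compare} shows that $\cJ$, $\cJ_0$, $L$ and $r^{-2}(\partial_s^2+\partial_\theta^2)$ all agree up to $O_*(\tau^{1/4})$, and the last operator annihilates $\ell^\pm$. The two cutoffs equal $1$ on the supports of $\psi_{in}$ and $\psi_{out}$ respectively. The terms in which they are differentiated have norm $\lesssim\tau^{1/8}$, by \eqref{Ufar} and \eqref{Vnear}. This proves \eqref{param}.
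\end{pf}

Let $M_a(u)$ be the normal graph of $u$ over $M_a$. We now solve the nonlinear equation, again up to a multiple of $Z$.

\begin{lem}\label{nonlinear}
For each $a\in I$ there are a function $u_a$ with $\|u_a\|_2\lesssim\tau^{8/5}$ and a number $\kappa_a$, continuous in $a$, such that $\cH(M_a(u_a))=\kappa_aZ$ and
\begin{equation}\label{kappa}
\kappa_a\int Z\xi\,d\mu-2\pi\tau^2\Big(R'-\frac{\beta_1}2\Big)\lesssim\tau^{21/10}.
\end{equation}
\end{lem}
\begin{pf}
Write $\cH(M_a(u))=E+\cJ u+\cQ(u)$. After rescaling by $1/\rho$, the hypersurface $M_a$ has bounded geometry, and $u$ becomes $u/\rho$. So $\rho\,\cQ(u)$ is of quadratic order in $u/\rho$ and its first two rescaled derivatives. Since $\rho\ge\tau$, on the ball $\|u\|_2\le\tau^{3/2}$ we have
\[
\|\cQ(u)-\cQ(u')\|_0\lesssim\tau^{-1}(\|u\|_2+\|u'\|_2)\|u-u'\|_2,\qquad\cQ(0)=0 .
\]
By lemmas \ref{error} and \ref{linear}, the map $u\mapsto-\cR(E+\cQ(u))$ is a contraction of this ball. Its fixed point $u_a$ satisfies $\|u_a\|_2\lesssim\tau^{8/5}$, and $\cH(M_a(u_a))=\kappa_aZ$ with $\kappa_a=-\kappa(E+\cQ(u_a))$.

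To see the continuity, fix $p,q$ and let $a_k\to a$. Then $M_{a_k}\to M_a$ smoothly, and a subsequence of $u_{a_k}$ converges in $C^2$. The cutoffs and solution operators from which $\cR$ and $\kappa$ are built pass to the limit, as does the uniformly convergent Neumann series. So the limit is a fixed point for the parameter $a$ in the same ball, and it equals $u_a$. Hence $\kappa_{a_k}\to\kappa_a$.

Since $\cJ$ is symmetric,
\[
\kappa_a\int Z\xi\,d\mu=\int E\xi\,d\mu+\int u_a\,\cJ\xi\,d\mu+\int\cQ(u_a)\,\xi\,d\mu .
\]
We have $\cJ_0(\sech s\cos\theta)=0$ and $\sech s=\tau/r$. By \eqref{compare}, $r^2\cJ\xi\lesssim\tau$ where the cutoff in $\xi$ is constant, and $r^2\cJ\xi\lesssim\tau^{1/2}$ where it is not. The second integral on the right is therefore $\lesssim\tau^{8/5+1/2}=\tau^{21/10}$. The third is $\lesssim\tau^{16/5-1}=\tau^{11/5}$. The first is given by \eqref{force}, and \eqref{kappa} follows.
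\end{pf}

With these lemmas in hand we choose the position of the neck. The function $\Phi(a)=R(a)-\beta(a)/2$ is $C^1$ on $I$, and $\Phi'=R'-\beta_1/2$. By lemma \ref{green}(2) and \eqref{pos},
\[
\Phi(\pi/4)-\Phi(a_\pm)\ge cq-C\log q .
\]
By the mean value theorem, there are $a_1\in(a_-,\pi/4)$ and $a_2\in(\pi/4,a_+)$ with $\Phi'(a_1)\ge1$ and $\Phi'(a_2)\le-1$. Then $\kappa_{a_1}>0>\kappa_{a_2}$ by \eqref{kappa}, so $\kappa_a=0$ for some $a$ between them. For this $a$ we set
\[
\Sigma_{p,q}=M_a(u_a).
\]
It satisfies $\cH=0$, so it is a smooth closed self shrinker, and it has the symmetry in (1).
\medskip

Near its waist, $M_a$ is a catenoid of size $\tau$ in an almost Euclidean metric. For $r\ge2\tau$ it consists of two graphs at distance at least $2\tau$ from each other, with curvature at most $C/\tau$. So $M_a$ has a tubular neighborhood of radius $c\tau$. Since $|u_a|\le\tau^{3/2}$, the hypersurface $\Sigma_{p,q}$ is embedded and isotopic to $M_a$. Now (2) follows from \eqref{region}.
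\medskip

On $\Sigma_{p,q}$ we have $h\lesssim\tau$. The part with $r\ge r_0$ consists of two graphs of slope $\lesssim\tau^{2/5}$, and the remaining part has area $\lesssim r_0^2$. This gives (3).

Finally, $\Sigma_{1,q}$ is the double of a solid torus, so it is diffeomorphic to $S^1\times S^2$. A rigid motion taking one closed self shrinker to another fixes the origin, which is the point to which both shrink. So $\max|h|$ is an invariant of congruence. On $\Sigma_{1,q}$ it is positive and tends to $0$ as $q\to\infty$. Hence these donuts represent infinitely many congruence classes, and theorem \ref{thm1} is proved.

\section{Proof of theorem \ref{thm2}}

By \eqref{area}, it is enough to compare $\cA(\Sigma_{p,q})$ with $4\pi^2$, the area of two copies of $S^3$. We start with $M_a$.

\begin{lem}\label{arealem}
We have $\cA(M_a)-4\pi^2+\pi|\gamma|\tau^2\lesssim\tau^{13/5}$.
\end{lem}
\begin{pf}
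We compare each half of $M_a$ with $S^3$, and we divide all areas by $|\gamma|\lesssim1$. As before, $r_1=2r_0$. In this proof, $\approx$ denotes equality up to an error $\lesssim\tau^2r_0=\tau^{13/5}$.

For $r\ge r_1$ we have $h_a=\tau G$. On either sheet,
\[
e^{-f}\sqrt{1+|\nabla h_a|^2}-1=\frac12\big(|\nabla h_a|^2-6h_a^2\big)+O_*\Big(\tau^3+\frac{\tau^4}{\rho^4}\Big).
\]
The error term has integral $\lesssim\tau^3+\tau^4/r_1^2\lesssim\tau^{14/5}$. Since $Lh_a=0$ in this region, integration by parts and lemma \ref{green} show that its excess of area is
\[
\approx-\frac1{2|\gamma|}\int_{\{r=r_1\}}h_a\,\partial_rh_a\approx-\pi\tau^2\log\frac{2r_1}\tau .
\]

For $r\le r_1$, the excess is the integral of $e^{-f}\sqrt{1+|\nabla h_a|^2}-1$ over $\{\tau\le r\le r_1\}$, minus the volume of $\{r<\tau\}$. Here $e^{-f}=1+O_*(\tau^2)$, and the volume element is $(1+O(r))\,dx$. For $r_0\le r\le r_1$, the function $h_a$ differs from the catenoid by $O_*(\tau r)$. So, up to an admissible error, we may replace the surface by the Euclidean catenoid and drop the weights. Define $s_1$ by $\tau\cosh s_1=r_1$. The excess is then
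\[
\approx\pi\tau^2(s_1+\sinh s_1\cosh s_1)-\pi r_1^2\approx\pi\tau^2\Big(\log\frac{2r_1}\tau-\frac12\Big).
\]
The logarithms cancel, and each half contributes $\approx-\pi\tau^2/2$.
\end{pf}

Passing from $M_a$ to $\Sigma_{p,q}$ changes the area by much less than $\tau^2$. Indeed, for $0\le t\le1$ we have $\|\cH(M_a(tu_a))\|_0\lesssim\tau^{8/5}$, so the first variation formula gives
\[
\cA(\Sigma_{p,q})-\cA(M_a)\lesssim\tau^{8/5}\,\|u_a\|_2\int\rho^{-2}d\mu\lesssim\tau^{16/5}.
\]
Combining this with lemma \ref{arealem} and \eqref{area}, we obtain
\[
\lambda(\Sigma_{p,q})=\lambda(S^3)\Big(2-(1+o(1))\frac{|\gamma|\,\tau^2}{2\pi}\Big)\qquad\text{as }q\to\infty .
\]
Since $cq\le|\gamma|\le Cq$, the theorem follows from \eqref{tau}.

\section{Proof of theorem \ref{thm3}}

We have $2\lambda(S^3)<3$ and $\sqrt6<3$. So by theorems \ref{thm1} and \ref{thm2}, the donuts $\Sigma_{1,q}$ belong to $\mathcal D$ for all large $q$.
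\medskip

After rescaling by $1/\tau$, a neighborhood of the waist of $\Sigma_{1,q}$ is $C^2$ close to the product of a catenoid and a line. Hence $\max|A|\ge c/\tau\ge e^{cq}$, which proves (1). By theorem \ref{thm2}, the numbers $\lambda(\Sigma_{1,q})$ converge to $2\lambda(S^3)$ and are all strictly smaller than it, which proves (2).
\medskip

For (3), recall that Angenent's donut in $\R^4$ is obtained by rotating a simple closed curve in an open half plane under $O(3)$. It therefore bounds a copy of $D^2\times S^2$, which is simply connected. By theorem \ref{thm1}(2), $\Sigma_{1,q}$ bounds a copy of $S^1\times D^3$, which is not. A homeomorphism of $\R^4$ taking one donut to the other would identify these bounded regions, so there is none. This completes the proof of theorem \ref{thm3}.

\begin{rem}
The products $\Sigma_{1,q}\times\R^{n-3}$ show that, for every $n\ge3$, bounded entropy and a fixed diffeomorphism type do not imply smooth compactness for properly embedded self shrinkers in $\R^{n+1}$. Our argument leaves open whether $\R^{n+1}$ contains infinitely many embedded shrinking donuts when $n\ne3$.
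\end{rem}

\end{document}
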